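\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks]{hyperref}
\setlist[enumerate]{format=\normalfont}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\m}{\mathfrak m}
\newcommand{\X}{\mathfrak X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\D}{\mathsf D}
\newcommand{\con}{\mathrm{con}}
\newcommand{\free}[1]{\C\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ini}{in}

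\begin{document}
\title[Realisation of Jacobi Algebras]{On the Realisation of Finite Dimensional Jacobi Algebras by Flops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite dimensional Jacobi algebra of a connected symmetric quiver is the contraction algebra of a smooth 3-fold flopping contraction. This settles the finite dimensional realisation conjecture of Brown--Wemyss for any number of curves, the case of one curve being due to Brown--Wemyss and Bi. It follows that isolated cDV singularities with a crepant resolution are in bijection with the derived equivalence classes of these Jacobi algebras. It also follows that their singularity categories are the only 2-periodic cluster categories with finitely many maximal rigid objects.
\end{abstract}
\maketitle

\section{Introduction}

Smooth 3-fold flops are classified by their contraction algebras. This paper addresses the question left open by that statement: which finite dimensional algebras are contraction algebras? We show that the two evident necessary conditions are sufficient. The algebra must come from a quiver with potential, and the quiver must be symmetric.

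For a suitable list of symmetric quivers, this is the finite dimensional case of the \emph{realisation conjecture} of Brown--Wemyss; see \cite[\S5]{W2} and \cite[4.11]{Da}. With one vertex, Brown--Wemyss proved it in types $A$ and $D$ \cite{BW1} and classified the algebras that occur \cite{BW2}, and Bi recently completed type $E$ \cite{Bi}. With several vertices, Zhang realised the type $A$ potentials on the doubled $A_n$ quiver \cite{Zh}. Two difficulties stand in the way of the general case.
\begin{enumerate}
\item There are infinitely many quivers, and on most of them it is unclear what a normal form for the potential should be.
\item The potential may be very degenerate. Each degeneration must either be shown to be infinite dimensional, whatever its higher terms, or be matched with a 3-fold.
\end{enumerate}
We treat the first using August's theorem that contraction algebras are closed under derived equivalence \cite{Au}, which allows us to choose a convenient member of each class. For the second we use families of bricks, together with a construction of 3-folds by gluing.

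\subsection{Algebraic Setting and Results}
A quiver is \emph{symmetric} if it has as many arrows $i\to j$ as $j\to i$, for all $i,j$. Loops are allowed. A potential is \emph{reduced} if all its terms have length at least three. The following is our main result.

\begin{thm}[Theorem \ref{main}]\label{mainintro}
Let $W$ be a reduced potential on a connected symmetric quiver $Q$. If $\Jac(Q,W)$ is finite dimensional, then it is the contraction algebra of a crepant resolution of a complete local isolated cDV singularity.
\end{thm}

By \cite{Au}, every such Jacobi algebra is therefore symmetric and silting-discrete, and its derived equivalence class contains only finitely many basic algebras.

The proof also describes the algebras. With at least two vertices, each is derived equivalent either to a \emph{star}, which is determined by three plane curves, or to a member of one of five \emph{exceptional} families (Theorem \ref{classification}).

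\subsection{Geometric Corollaries}
The Donovan--Wemyss conjecture, proved in \cite{JKM}, recovers a cDV singularity from the derived category of a contraction algebra. Theorem \ref{mainintro} turns this into a bijection, one side of which involves no geometry.

\begin{cor}[Corollary \ref{bijection}]
Isomorphism classes of complete local isolated cDV singularities admitting a crepant resolution correspond bijectively to derived equivalence classes of the algebras in Theorem \ref{mainintro}.
\end{cor}

The results of \cite{Au} are proved for 2-Calabi--Yau categories with $\Sigma^2\cong\mathrm{id}$ and finitely many maximal rigid objects, with cDV singularities supplying the examples. Among cluster categories there are no others.

\begin{cor}[Corollary \ref{categories}]
Let $W$ be a reduced potential on a connected quiver $Q$, with $\Jac(Q,W)$ finite dimensional, and let $\cC$ be its cluster category. The following are equivalent.
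\begin{enumerate}
\item $Q$ is symmetric.
\item $\cC$ satisfies $\Sigma^2\cong\mathrm{id}$ and has finitely many basic maximal rigid objects.
\item $\cC\simeq\underline{\mathrm{CM}}\,R$ for a complete local isolated cDV singularity $R$.
\end{enumerate}
\end{cor}

We quote the one vertex case of Theorem \ref{mainintro} from \cite{Bi}, and the proof for two or more vertices does not depend on it. From four vertices onwards we use the classification of crystallographic arrangements \cite{CH,CL}. The realisation conjecture also has an infinite dimensional part, concerning divisorial contractions, which is not treated here.

\subsection{Conventions}
We work over $\C$. Paths compose from left to right, and modules are right modules. Path algebras and coproducts are completed, ideals are closed, and $\m$ is the arrow ideal. Potentials are taken up to cyclic permutation, $\partial$ denotes a cyclic derivative, and $O_n$ denotes terms of length at least $n$. A \emph{brick} is a finite dimensional module with endomorphism ring $\C$.

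\section{Preliminaries}

\subsection{Jacobi Algebras}

\begin{setup}
An algebra $\Lambda$ is called \emph{balanced} if it is finite dimensional and $\Lambda\cong\Jac(Q,W)$, with $Q$ connected and symmetric and $W$ reduced.
\end{setup}

By the splitting lemma \cite{DWZ,BW1}, quadratic terms may be allowed in $W$, provided that $\Lambda$ is indecomposable. Write $\Gamma$ for the Ginzburg dg algebra \cite{Gi}. We use the following facts.
\begin{enumerate}[label=(J\arabic*)]
\item The category $\mathrm D_{\rm fd}(\Gamma)$ is 3-Calabi--Yau with heart $\operatorname{mod}\Lambda$. Its Euler form vanishes exactly when $Q$ is symmetric. The cluster category $\cC=\per\Gamma/\mathrm D_{\rm fd}(\Gamma)$ is 2-Calabi--Yau, and has a cluster-tilting object $T$ with $\Hom_\cC(T,\Sigma^iT)=H^i\Gamma$ for $i\le0$ \cite{Am}.
\item Let $X_1,\dots,X_r\in\mathrm D_{\rm fd}(\Gamma)$ have no negative extensions and satisfy $\dim\Hom(X_i,X_j)=\delta_{ij}$. Their extension closure is the category of finite dimensional modules over the Jacobi algebra of a reduced potential on their $\Ext^1$-quiver \cite{KS,V2}.
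\item A quotient by an ideal $I$ is finite dimensional if and only if $\m^N\subseteq I+\m^{N+1}$ for some $N$. This is an open condition on the relations, and it allows us to assume that $W$ is a polynomial.
\end{enumerate}
Let $K$ be the algebraic closure of $\C(\!(\hbar)\!)$. Given a polynomial potential $U$, possibly with linear terms, let $\Lambda_\hbar$ be the Jacobi algebra of $W+\hbar U$ over $\C[[\hbar]]$, and put $\Lambda_K=\Lambda_\hbar\otimes K$. Nakayama's lemma gives
\begin{equation}\label{nak}
\dim_K\Lambda_K\le\dim_\C\Lambda .
\end{equation}

The cases of the next lemma that we need are known \cite{BW1,Bi}. We include a proof, based on the semicontinuity argument of \cite{IS}.

\begin{lemma}\label{onevertex}
The following potentials on one vertex have infinite dimensional Jacobi algebras.
\begin{enumerate}
\item Any reduced potential in at least three variables.
\item Any potential in $x,y$ whose terms all have weight at least that of $xyxy$, for some positive weights.
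\item $x^3+y^4+\gamma(xy^2)^2+\delta(xy)^3+O_7$, where $\gamma\delta=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
On a quiver with positive weights, let $W_0$ be homogeneous of weight $d$, with $H^{-1}\Gamma=0$ and $H^0\Gamma$ infinite dimensional. As $W$ ranges over the potentials of weight at least $d$, consider $\Gamma^{-2}\to\Gamma^{-1}\to\Gamma^0$ modulo terms of large weight. This complex is exact in the middle at $W_0$, so both ranks are maximal there. Hence every such $W$ has infinite dimensional Jacobi algebra.

We may take $W_0=x[y,z]$ or $W_0=[x,y]^2$, since the polynomial ring and the enveloping algebra of the Heisenberg Lie algebra are 3-Calabi--Yau. This gives (2), and (1) for three variables. With more variables, add general multiples of the squares of the extra ones and use (J3). Passing to skew group algebras by $\mathbb Z/3$ and $\mathbb Z/2$, the same conclusion holds on the quiver $Q_r$ with $r$ vertices and one arrow $i\to j$ for all $i,j$. It applies to potentials in $O_3$ when $r=3$, and in $O_4$ when $r=2$.

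For (3), changes of variable remove from $O_7$ all words containing $x^2$ or $y^3$, leaving products of $xy$ and $xy^2$. If $\delta=0$, every term except $x^3$ then contains $y$ at least four times. Add $\hbar x$, and complete over $K$ at the two one-dimensional modules with $y=0$ and $3x^2+\hbar=0$. Writing $x$ as a block diagonal matrix gives a potential on $Q_2$ with two extra loops. (The off-diagonal blocks of $\partial_xW$ vanish automatically, since $\partial_xW$ commutes with $x$.) The extra loops split off, leaving a potential in $O_4$ on $Q_2$. So $\Lambda$ is infinite dimensional by \eqref{nak}. If $\gamma=0$, every term except $y^4$ contains $x$ at least three times, and we add $\hbar y$ and use $Q_3$.
\end{proof}

\subsection{Silting Theory}
We also need the following, for $\Lambda$ a finite dimensional Jacobi algebra.
\begin{enumerate}[label=(S\arabic*)]
\item Over any finite dimensional algebra, a two-term presilting complex is determined by its class in $K_0(\operatorname{proj})$. If it is minimal, its two terms have no common summand \cite{AIR}.
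\item Two-term silting complexes $P$ for $\Lambda$ correspond to cluster-tilting objects of $\cC$, and lift to silting objects $\widetilde P$ of $\per\Gamma$. The associated heart in $\mathrm D_{\rm fd}(\Gamma)$ is $\operatorname{mod}\End(\widetilde P)$. Its simples have the form $M$ or $M[1]$ for bricks $M$, and their classes form the basis dual to the summands of $P$ \cite{AIR,BY}.
\item If there are finitely many basic two-term silting complexes, their cones form a complete fan, and every brick arises as in (S2). In particular there are finitely many bricks \cite{DIJ,As}.
\end{enumerate}

\section{The Derived Equivalence Class}

In this section $\Lambda$ is balanced. We find a member of its derived equivalence class that has a simple presentation.

\subsection{The Root System}

\begin{lemma}\label{mutation}
The algebra $\Lambda$ is weakly symmetric. Each basic two-term silting complex $P$ is tilting, and $\End(P)\cong\End(\widetilde P)$ is balanced.
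\end{lemma}
\begin{proof}
Let $I_i$ be the injective hull of the simple $S_i$. The vanishing of the Euler form gives
\[
\dim\Hom(I_i,S_j)-\dim\Ext^1(I_i,S_j)=\delta_{ij}.
\]
So the minimal projective presentation of $I_i$ has the class of $e_i\Lambda$. This presentation is presilting, since $I_i$ corresponds to the rigid object $\Sigma^2T_i$. Hence $I_i\cong e_i\Lambda$ by (S1), and $\Sigma^2T\cong T$.

By (S1) again, $P$ is stable under the Nakayama functor, so it is tilting. Since $H^{-1}\Gamma\cong\Hom_\cC(T,\Sigma T)=0$, we have $\End(\widetilde P)\cong\End(P)$. This algebra is balanced by (J1), (J2) and (S2).
\end{proof}

Let $\Phi$ be the set of dimension vectors of bricks and their negatives. We call its elements \emph{roots}. Deforming to a semisimple algebra, as in the next proof, is an idea familiar from the geometric setting \cite{HT}; see also \cite{Da}.

\begin{prop}\label{roots}
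The following hold.
\begin{enumerate}
\item $\Lambda$ has finitely many bricks $M$, and each has $\dim\Ext^1(M,M)\le2$.
\item The cones of the two-term silting complexes are the chambers of the arrangement $\{\alpha^\perp\mid\alpha\in\Phi\}$. The simple roots of each chamber form a $\mathbb Z$-basis, so the arrangement is crystallographic.
\item Every chamber is the positive chamber of a balanced algebra derived equivalent to $\Lambda$, with the same roots.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $M$ be a brick arising in (S2), of dimension $d$. Let $\mathcal P\ni W$ be the space of potentials of length at most $N\gg0$, with linear terms allowed. We claim that, for a general member of $\mathcal P$, all representations of dimension at most $d$ satisfying the Jacobi relations are semisimple.

Let $S,S'$ be simple representations of $Q$ of dimension at most $d$, possibly equal and not necessarily nilpotent, and let $I$ be the annihilator of $S\oplus S'$. The uncompleted path algebra modulo $I^3$ is Morita equivalent to the path algebra of the $\Ext^1$-quiver of $\{S,S'\}$ modulo paths of length three. This quiver is symmetric, and $\mathcal P$ surjects onto its linear and quadratic potentials. The linear terms vanish exactly when $S$ and $S'$ satisfy the Jacobi relations, and this imposes as many conditions as $\{S,S'\}$ has moduli. An extension between them satisfying the relations forces the quadratic term to be degenerate, which is a further condition. The claim follows by counting dimensions.

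Choose $U\in\mathcal P$ general. The extension closure of $M$ is the module category of a quotient of $\End(P)$. So $M$ is an isolated critical point of $\operatorname{Tr}W$ on the smooth moduli space of bricks of $Q$. The critical locus of $\operatorname{Tr}(W+\hbar U)$ near $M$ is then finite and flat over $\C[[\hbar]]$. Thus $M$ deforms to a brick $M_K$ over $\Lambda_K$, which is simple by the claim. Now \eqref{nak} gives $d^2\le\dim\Lambda$.

So only finitely many bases occur in (S2), and (S1) and (S3) show that there are finitely many bricks. The bound on $\Ext^1$ follows from (J2) and Lemma \ref{onevertex}(1).

(2) Any two-term silting complex $P'$ lifts to $\Lambda_\hbar$, and the lift is presilting by Nakayama's lemma. Over $\Lambda_K$, the projective cover of $M_K$ occurs in at most one term of its minimal form. Hence the cone of $P'$ lies on one side of $[M]^\perp$. Since every wall lies in such a hyperplane, (2) follows.

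(3) Let $\mu_i\Lambda$ be the left mutation at $i$. A two-term silting complex $P'$ without $e_i\Lambda$ in degree zero satisfies $\mu_i\Lambda\ge P'\ge\Lambda[1]\ge\mu_i\Lambda[1]$, so it is also two-term over $\End(\mu_i\Lambda)$. The arrangements of the two algebras therefore agree on a half-space, and so coincide. Roots are primitive, so they agree too. Now cross one wall at a time.
\end{proof}

\subsection{Centred Chambers}
The \emph{graph} of a chamber with simple roots $\alpha_i$ has an edge between $i$ and $j$ when $\alpha_i+\alpha_j\in\Phi$. The corresponding quiver is the double of this graph with some loops added, since parallel arrows between distinct vertices would give infinitely many bricks.

\begin{defn}
A chamber is \emph{centred} at $c$ if both of the following hold.
\begin{enumerate}
\item Its graph is a union of paths which start at $c$ and are otherwise disjoint.
\item For $j\ne c$ with neighbours $i$ and possibly $k$, none of $\alpha_i+2\alpha_j$, $2\alpha_j+\alpha_k$ and $\alpha_i+2\alpha_j+\alpha_k$ is a root.
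\end{enumerate}
\end{defn}

\begin{prop}\label{centred}
Some chamber is centred.
\end{prop}
\begin{proof}
Put $c_{ij}=\max\{n\mid\alpha_j+n\alpha_i\in\Phi\}$. Crossing the wall $\alpha_i^\perp$ replaces $\alpha_i$ by $-\alpha_i$, and $\alpha_j$ by $\alpha_j+c_{ij}\alpha_i$.

\emph{Rank two.} The fan defines a smooth toric surface, and the $-c_{ij}$ are the self-intersections of its boundary curves. There are at least six of these, so some $c_{ij}$ is $1$. That chamber is centred at $j$.

\emph{Rank three.} Write $|c|=\sum_{i\ne j}c_{ij}$. Around a ray lying in $n$ chambers, the numbers $c_{ij}+c_{ji}$ for the two walls through that ray sum to $6n-24$, by Noether's formula for toric surfaces. Euler's formula for the sphere then gives
\[
\sum_{\text{chambers}}(6-|c|)=48 .
\]
Suppose that no chamber is centred. A chamber with $|c|\le5$ has graph $1-2-3$. As it is not centred at $2$, we may assume $c_{32}=2$ and $c_{12}=c_{21}=c_{23}=1$, so $|c|=5$. As it is not centred at $3$, the vector $\alpha_1+2\alpha_2+\alpha_3$ is a root. Across the wall $\alpha_2^\perp$, the graph is therefore a triangle, and still $c_{32}\ge2$. A chamber obtained in this way across $n$ of its walls has entries at least $2$ in $n$ different columns, so $|c|\ge6+n$. The sum above is thus at most zero, a contradiction.

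\emph{Rank at least four.} Every crystallographic arrangement of rank at least four is a restriction of a Weyl arrangement \cite{CH,CL}. In the classical cases the primitive roots form $A_r$, $B_r$, $D_r$, or $D_r$ together with $\pm2e_i$ for $i>k$, where $k<r$. The standard chamber is centred, respectively, at any vertex, at the short simple root, at the branch vertex, and at $e_{r-1}-e_r$. For $F_4$ it is centred at the middle short root.

It remains to restrict $E_n$ along a set $J$ of at most $n-4$ nodes. The case $D_4\subset E_8$ gives $F_4$. Every other such $J$ is conjugate to a set avoiding the branch node, as one reads off from the list of parabolic subgroups. In a positive root involving the branch node, the coefficients weakly decrease along each arm. In any other positive root they are at most one. So the standard chamber is centred at the branch node.
\end{proof}

\subsection{Presentations by Legs}
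A \emph{leg} is a sequence $P=(P_1,\dots,P_m)$ of elements of order one in $\C[[z,t]]$, called its \emph{branches}. We also write $P$ for their product. The leg is \emph{long} if $m\ge2$, and \emph{short} if $m=1$. Let $L(P)$ be the $\C[[z,t]]$-algebra with vertices $0,\dots,m-1$, arrows $a_i\colon i-1\to i$ and $b_i\colon i\to i-1$, and relations
\[
a_ib_i=P_ie_{i-1},\qquad b_ia_i=P_ie_i,\qquad P_me_{m-1}=0 .
\]
It depends on the branches only up to units.

\begin{defn}
A \emph{datum} $\D$ consists of legs $P^1,\dots,P^k$, a complete free algebra $F$ of rank $k$, and elements $z_j,t_j\in\m$ which together generate $F$ and satisfy $\sum_j[z_j,t_j]=0$.

The algebra $\Lambda(\D)$ is the coproduct of $F$ and the $L(P^j)$, with the vertex of $F$ and all the vertices $0$ identified to a single vertex $c$, and with $ze_0=z_j$ and $te_0=t_j$ in the $j$th leg. Thus
\[
B(\D):=e_c\Lambda(\D)e_c=F/\big(P^j(z_j,t_j),\,[z_j,t_j]\big)_{j}.
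\]
The datum is \emph{finite} if $\Lambda(\D)$ is finite dimensional. Two data are \emph{equivalent} if their algebras $\Lambda(\D)$ are isomorphic.
\end{defn}

By considering $\Lambda e_c\Lambda$ and $\Lambda/\Lambda e_c\Lambda$, we see that $\D$ is finite exactly when $B(\D)$ is finite dimensional and no leg has a repeated branch. In particular, finiteness does not depend on the order of the branches.

The linear parts of the $z_j,t_j$ embed $(\m/\m^2)^*$ as a Lagrangian subspace $\mathcal L$ of a sum of $k$ planes. After a general change of coordinates in $\mathrm{SL}_2^k$, the $z_j$ alone generate $F$. Whenever they do, $t_j=\partial_{z_j}V$ for a unique potential $V$ \cite{Vo}, which we call the \emph{potential} of $\D$.

\begin{prop}\label{legs}
If $\D$ is finite, then $\Lambda(\D)$ is balanced. Conversely, a balanced algebra whose positive chamber is centred has the form $\Lambda(\D)$.
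\end{prop}
\begin{proof}
In general coordinates, $\D$ has a potential $V$ and each branch is $t-G_i'(z)$. For each leg, place a loop $s_i$ at vertex $i$, put $s_0=z_j$ and $s_m=0$, and add to $V$ the terms
\[
\sum_{i=1}^{m}\big(G_i(s_i)-G_i(s_{i-1})\big)+\sum_{i=1}^{m-1}(s_ib_ia_i-s_{i-1}a_ib_i).
\]
The resulting Jacobi algebra is $\Lambda(\D)$.

For the converse, label each path in the graph as in $L(P)$. At a vertex $i\ne c$, put $X=b_ia_i$ and $Y=a_{i+1}b_{i+1}$, omitting $Y$ at the end of the path. Let $q_i$ be the part of $W$ that is quadratic in $X$, $Y$ and the loops at $i$. Terms $(a_ib_i)^2$ may be assigned to either vertex.

Suppose that a nonzero functional on the span of the loops kills their combination multiplying $X$ in $q_i$. Following $a_i$ by this loop direction gives a uniserial brick of class $\alpha_{i-1}+2\alpha_i$, which is excluded. The same applies to $Y$. So there is at most one loop $s$, and if there is one then $sX$ and $sY$ both occur in $q_i$. If there is no loop then $XY$ occurs, since otherwise the path $a_ia_{i+1}b_{i+1}$ gives a uniserial brick of class $\alpha_{i-1}+2\alpha_i+\alpha_{i+1}$. In every case,
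\begin{equation}\label{span}
X\text{ and }\partial_Xq_i\text{ span }\langle X,Y,s\rangle/\partial_sq_i,
\end{equation}
and so do $Y$ and $\partial_Yq_i$ when $i$ is not an end.

Give loops weight two and other arrows weight one, so that the lowest part $W_4$ of $W$ has weight four. By \eqref{span}, the derivatives of $W_4$ allow us to rewrite $a_i\,g(X,Y,s)\,b_i$ as a polynomial in the weight two cycles at vertex $i-1$. Working inwards, every cycle becomes such a polynomial at its innermost vertex. Each rewriting in weight $d>4$ is achieved by a change of variables, up to terms of higher weight. We may therefore assume that
\[
W=V+\sum_{i\ne c}U_i(X,Y,s),
\]
where $V$ is a potential in the loops at $c$ and the elements $z_j=a_1b_1$, and $U_i$ has quadratic part $q_i$.

Put $T_i=-\partial_XU_i$, $T_i'=\partial_YU_i$ and $T_0'=\partial_{z_j}V$. The relations along the path are
\[
a_iT_i=T'_{i-1}a_i,\qquad T_ib_i=b_iT_{i-1}',\qquad\partial_sU_i=0,
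\]
and they imply $[X,T_i]=0$. By \eqref{span}, at an interior vertex both $(X,T_i)$ and $(Y,T_i')$ freely generate $\free{X,Y,s}/(\partial_sU_i)$. At the end, this algebra is a power series ring in one variable, generated by $X$ and $T_i$. Identifying $(Y,T'_{i-1})$ at vertex $i-1$ with $(X,T_i)$ at vertex $i$ thus turns the path into some $L(P)$. Finally, each loop at $c$ is a short leg with $P=t$.
\end{proof}

\section{Normal Forms}

\subsection{Changes of Variable}
The following elementary operations give equivalent data.
\begin{enumerate}
\item We may apply an element of $\mathrm{SL}_2$, or a \emph{shear} $t\mapsto t+g(z)$, to one leg. A shear adds a series in $z_j$ to $V$.
\item A short leg can be brought to the form $P^j=t$. If $t_j\notin\m^2$, we may delete it and replace $F$ by $F/(t_j)$; the other variables still generate because $\mathcal L$ is Lagrangian.
\item If $P^j=t$ and $\D$ has a potential, then $z_j$ is an ordinary loop, and we may add to it any series in the other variables.
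\end{enumerate}

To remove higher terms, give $z_j$ weight $\omega_j\in(0,1)$ and $t_j$ weight $1-\omega_j$. Suppose that $V=V_0+(\text{weight}>1)$, where $V_0$ has weight one and may be zero. Write $\ini P^j$ for the part of lowest weight, and set
\[
B_0=F/\big(\ini P^j(z_j,\partial_{z_j}V_0),\,[z_j,\partial_{z_j}V_0]\big)_j .
\]

\begin{lemma}\label{moves}
Let $h$ have weight $d>1$, and suppose that its class in $B_0/[B_0,B_0]$ is $\sum_jf_j(z_j,t_j)$ for some polynomials $f_j$. Then $\D$ is equivalent to a datum with potential $V+h+(\text{weight}>d)$, whose branches have the same initial forms. An infinite sequence of these operations, with $d\to\infty$, converges to an equivalent datum.
\end{lemma}
\begin{proof}
A potential $H$ of weight at least $d$ on $\free{z_j,t_j}$ defines a derivation by $Dz_j=-\partial_{t_j}H$ and $Dt_j=\partial_{z_j}H$. This kills $\sum[z_j,t_j]$, so composing $\free{z_j,t_j}\to F$ with $\exp D$ gives new elements $z_j',t_j'$ with a potential $V'$. Expanding $dV'=\sum t_j'\,dz_j'$ to first order gives
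\[
V'=V+H(z,\partial V_0)+(\text{weight}>d).
\]
It therefore suffices to treat noncommutative lifts of $H=f(z_j,t_j)$, $H=[z_j,t_j]g$ and $H=P^j(z_j,t_j)g$, with $g\in\m$. The first is a change of coordinates in one plane, which we apply to the branches as well.

For the other two, we show that $D$ extends to the coproduct of the $L(P^j)$; then $\exp D$ gives the required isomorphism. In this coproduct, $D$ vanishes on the other legs. For $H=[z_j,t_j]g$, it is inner on leg $j$.

Consider $H=Pg$. Let a series in $z,t,z',t'$ act by $*$, with the unprimed variables multiplying on the left and the primed ones on the right. Then $Dz=-\Delta_tP*g$ and $Dt=\Delta_zP*g$, where
\[
(z-z')\Delta_zP+(t-t')\Delta_tP=P(z,t)-P(z',t').
\]
Changing the choice of $\Delta P=(\Delta_zP,\Delta_tP)$ alters $D$ by an inner derivation. Put $Q_i=P_{i+1}\cdots P_m$, so that $Q_ie_i=0$, and choose
\[
\Delta Q_{i-1}=P_i(z,t)\,\Delta Q_i+Q_i(z',t')\,\Delta P_i,\qquad \Delta Q_m=0 .
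\]
With $g_0=g$ and $g_i=b_ig_{i-1}a_i$, define
\begin{gather*}
D(ze_i)=-\Delta_tQ_i*g_i,\qquad D(te_i)=\Delta_zQ_i*g_i,\qquad Da_i=0,\\
Db_i=(\Delta_tP_i\,\Delta_zQ_i-\Delta_zP_i\,\Delta_tQ_i)*(b_ig_{i-1}).
\end{gather*}
Substituting, and using $Q_ie_i=0$, shows that these formulas respect the relations of $L(P)$. As $d\to\infty$ the automorphisms tend to the identity $\m$-adically, which gives the last statement.
\end{proof}

\subsection{Obstructions to Finiteness}
For a leg $P$, let $r_i\le\infty$ be the order of $P_i(z,0)$, and put
\[
r(P)=(r_1,\dots,r_m),\qquad p(P)=\sum r_i,\qquad o_n(P)=\sum\min(r_i,n-1).
\]
Thus $o_n(P)$ is the order of $P$ when $z,t$ have weights $1,n-1$.

Let $M$ be a finite dimensional $B(\D)$-module. For each leg, choose a flag $M=K_0\supseteq\dots\supseteq K_m=0$ of $\C[[z_j,t_j]]$-submodules with $K_{i-1}P_i\subseteq K_i$. This defines a $\Lambda(\D)$-module, in which $a_i$ acts by $P_i$ and $b_i$ by inclusion. Morphisms between such modules are the $B(\D)$-linear maps preserving the flags. When no flag is mentioned, we use $K_i=MP_1\cdots P_i$, which every map preserves.

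By Propositions \ref{roots}(1) and \ref{legs}, a finite datum has only finitely many bricks.

\begin{lemma}\label{small}
Let $\D$ be finite.
\begin{enumerate}
\item At most three legs are long.
\item Suppose that $B(\D)$ has a quotient $\C[\epsilon]/\epsilon^n$ in which $z_j=t_j=0$ for a long leg $j$. Then $n\le3$. If $n=3$, this leg has exactly two branches. If $n\ge2$, it is the only such long leg.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take four lines in the trivial module $\C^2$. For (2), take $M=\C[\epsilon]/\epsilon^n$ with the following flags, whose later terms are zero.
\begin{itemize}
\item For $n=4$, take $K_1=\langle1,\epsilon+\lambda\epsilon^3\rangle$.
\item For $n=3$ and at least three branches, take $K_1=\langle1,\epsilon+\lambda\epsilon^2\rangle$ and $K_2=\langle1\rangle$.
\item For $n=2$ and two legs, take the lines $\langle1\rangle$ and $\langle1+\lambda\epsilon\rangle$.
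\end{itemize}
Each case gives infinitely many bricks.
\end{proof}

When there are two legs, we call them $P(x,t)$ and $P'(y,\tau)$, and write $p=p(P)$ and $q=p(P')$.

\begin{lemma}\label{twolegs}
A datum with two legs is not finite in either of the following cases.
\begin{enumerate}
\item $o_3(P')\ge4$, the potential $V$ contains no pure powers, and either $V=xy^2+O_4$ with $p\ge4$, or $V=bxy^3+O_5$ with $p=2$ and $b\in\C$.
\item $r(P')=(r,1)$ with $r\ge2$, we have $p\ge5$, and $V=xy^2+x^3y+\frac15x^5+(\text{weight}>5)$, where $x,y$ have weights $1,2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By (J3), we may add general multiples of $t$ to $P$ and of $\tau(\tau-y^2)$ to $P'$. Then $P$ is short with the same $p$, and $P'$ has two distinct branches of the form $\tau+O(y^2)$. Take $M=\C[x]/x^2$ with $y=0$, and $K_1=\langle1\rangle$. This is a brick.

Consider first order deformations $(\dot x,\dot y)$ with $\dot y$ preserving $K_1$. They form a space of dimension seven. For any matrix $A$, the matrix $xA+Ax$ lies in $\langle1,x\rangle$, and $xAx$ is a multiple of $x$. The latter vanishes if the coefficient of $1$ in the former does. Words of length at least four have zero variation.

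In the first case, $\dot\tau\in\langle1,x\rangle$ and $\dot t$ is a multiple of $x\dot yx$, so the two conditions $\dot\tau=0$ imply all the relations. In the second case, $\dot t=\dot\tau=0$ and $\dot P\in\langle1,x\rangle$, again giving two conditions. Changes of basis preserving $K_1$ account for two more dimensions. So $\dim\Ext^1(M,M)\ge3$, contrary to Proposition \ref{roots}(1).

(2) Let $A$ be the quotient of $F$ by all words of weight at least five and by the branch $P_1'=xy+yx+x^3+\cdots$. Put $M=A/yA$. The relations $P_1'$, $P_1'x$ and $xP_1'$ show that $M$ has basis $1,x,\dots,x^4$, with
\[
xy\in-x^3+\C x^4,\qquad xyx=-x^4,\qquad x^2y=0 .
\]
So $t=y^2+x^2y+xyx+yx^2+x^4+\cdots$ acts as zero. As $P\in(t,x^5)$, it follows that $M$ is a $B(\D)$-module. Its endomorphisms are the multiplications by $\ker y=\langle1,x^2,x^3,x^4\rangle$. The subspaces $K_1=\langle1,x^2+\lambda x^3\rangle$ therefore give pairwise non-isomorphic bricks.
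\end{proof}

\subsection{Stars}
A \emph{star} is a datum with three legs in which $t_1\equiv t_2\equiv t_3$ and $z_1+z_2+z_3\equiv0$ modulo $\m^2$. Using $x=z_1$, $y=z_2$ and $s=t_3$ as generators, it has a potential
\[
V=s(x+y)+\Psi(x,y,s),\qquad\Psi\in O_3,\qquad z_3=-\partial_sV .
\]
The star is \emph{exact} if $\Psi=0$, and \emph{$n$-flat} if $\Psi(x,y,0)\in O_n$. Exact stars with short legs are the three-direction potentials used in \cite{Bi}; compare \cite{Ka}. A datum with two legs and potential in $O_3$ can be viewed as a star with $P^3=t$.

A leg is \emph{$n$-settled} if all $r_i\le n-2$. Write $p_j=p(P^j)$.

\begin{lemma}\label{flatten}
Let $\D$ be an $n$-flat star, with $n\ge3$.
\begin{enumerate}
\item Suppose that the degree $n$ part of $\Psi(x,y,0)$ is a combination of $x^n$, $y^n$ and $(x+y)^n$, modulo multiples of $z_j^{p_j}$ for the $n$-settled legs. Then $\D$ is equivalent to an $(n+1)$-flat star, whose legs differ only by the corresponding shears $t\mapsto t+\lambda z^{n-1}$.
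\item Suppose that two legs are $n$-settled with $p_j=2$, or that all three are $n$-settled with $\sum1/p_j>1$. Then $\D$ is equivalent to an exact star.
\end{enumerate}
\end{lemma}
\begin{proof}
Use weights proportional to $1$ for the $z_j$ and $n-\frac32$ for the $t_j$. Then $V_0=s(x+y)$, the element $s$ is central in $B_0$, and each $n$-settled leg has initial form $z^{p_j}$. The lowest terms of $\Psi$ are those of degree $n$ in $x,y$, so (1) follows from Lemma \ref{moves}.

For (2), it suffices by the same lemma to show that the powers of the $z_j$ span $A/[A,A]$, where $A=\C\langle z_1,z_2,z_3\rangle/(\sum z_j,z_j^{p_j})$ and $j$ runs over the settled legs in question. If $z_1^2=z_2^2=0$, the only other cyclic words are $(z_1z_2)^i=\frac12z_3^{2i}$.

In the Dynkin case, $A=e\Pi e$, where $\Pi$ is the preprojective algebra and $e$ is the branch vertex. Send each cycle of the doubled diagram to its class in $A/[A,A]$ if it meets the branch vertex, and to zero otherwise. Since $\Pi/[\Pi,\Pi]$ vanishes in positive degree \cite{MOV}, every cycle is, cyclically, a sum of products of a path and a preprojective relation. Such a product maps to zero if the path meets the branch vertex. Otherwise it involves only one arm, and maps to a multiple of a power of some $z_j$.
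\end{proof}

\begin{lemma}\label{affine}
Let $\D$ be an $n$-flat star with a long leg $l$ such that $o_n(P^l)\ge n$. Give $x,y,s$ weights $1,1,n-1$. Call another leg \emph{deep} if $P^j(z_j,t_j)$ lies in $(t_l)$ modulo weight at least $n$; this holds if $o_n(P^j)\ge n$. Then $\D$ is not finite in any of the following cases.
\begin{enumerate}
\item $n=3$, and both other legs are deep.
\item $n=4$, one other leg is deep, and the third is $4$-settled with $p_j=2$.
\item $n=6$, and the other legs are $6$-settled with $p_j=2$ and $p_j=3$ respectively.
\end{enumerate}
\end{lemma}
\begin{proof}
Add a general multiple of $zt$ to $P^l$. It then has two distinct branches, the first of weight at least $n-1$. Let $A$ be the quotient of $B(\D)$ by $t_l$ and all terms of weight at least $n$. Each $t_j$ is killed by the radical of $A$. So $A$ has a basis consisting of the words of length less than $n$ in the other two $z_j$ which avoid $z_j^{p_j}$ for the settled legs listed. In the three cases, the numbers of such words of each length are
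\[
1,2,4;\qquad1,2,3,5;\qquad1,2,3,4,5,7 .
\]
Left multiplication by the sum of the two generators is injective on each of the corresponding monomial algebras. Hence the weight $n-1$ part of $M=A/z_lA$ has dimension two. Factor out any line in it, and let $K_1$ for leg $l$ be spanned by the generator. This gives infinitely many bricks.
\end{proof}

\begin{cor}\label{stars}
A finite star is equivalent to an exact star in each of the following cases.
\begin{enumerate}
\item All three legs are long.
\item It is $4$-flat, one leg is $4$-settled with $p_j=2$, and the others are long.
\item It is $5$-flat, two legs are $5$-settled with $p_j=2$ and $3$, and the third is long.
\end{enumerate}
\end{cor}
\begin{proof}
A long leg with $o_n<n$ is $n$-settled, with $p_j<n$.

In case (1), Lemma \ref{affine}(1) gives a $3$-settled leg with $p_j=2$. The three cubes and the multiples of $z_j^2$ span all cubics, so Lemma \ref{flatten}(1) reduces us to case (2).

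In case (2), Lemma \ref{affine}(2) gives a second $4$-settled leg, with $p_j=2$ or $3$. If $p_j=2$, apply Lemma \ref{flatten}(2). Otherwise call the two variables $x$ and $y$. Modulo $x^2$ and $y^3$, the only cyclic words of degrees four and five are
\begin{equation}\label{fourfive}
xyxy\equiv\tfrac12(x+y)^4,\qquad xyxy^2\equiv\tfrac15(x+y)^5 .
\end{equation}
The first reduces us to case (3), and the second then makes the star $6$-flat. By Lemma \ref{affine}(3), the last leg is $6$-settled with $p_j\le5$, so Lemma \ref{flatten}(2) applies.
\end{proof}

\subsection{The Classification}

\begin{defn}\label{exceptional}
A datum with two legs is \emph{exceptional} if $V=V_0+(\text{weight}>1)$ and its initial forms are as in one of the following rows.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c|c}
&(\omega_x,\omega_y)&V_0&\ini P&\ini P'\\\hline
\mathrm I&(\frac29,\frac7{18})&xy^2&x^3&\tau^2\\
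\mathrm{II}&(\frac29,\frac7{18})&xy^2&x^3&y\tau\\
\mathrm{III}&(\frac15,\frac25)&xy^2+x^3y+\frac15x^5&x^4\text{ or }t-\lambda x^4\ (\lambda\ne0)&y\tau\\
\mathrm{IV}&(\frac{11}{50},\frac{13}{50})&xy^3&x^2&y\tau\\
\mathrm V&(\frac16,\frac13)&\frac13y^3+x^2y^2+\frac12xyxy+\mu x^4y&x^4&\tau
\end{array}
\]
\end{defn}

\begin{thm}\label{classification}
A finite datum with a long leg is equivalent either to an exceptional datum, or to an exact star with all $p_j<\infty$ and $\sum1/p_j>1$.
\end{thm}
\begin{proof}
Apart from those in Step 2, the exact stars found below have all $p_j\ge2$. For these the numerical condition is automatic, because $B(\D)/(s)=\free{z_1,z_2,z_3}/(\sum z_j,z_j^{p_j})$ is finite dimensional only in the Dynkin cases.

\textbf{Step 1: the number of legs.} After deleting short legs, we may assume that every $P^j(z_j,t_j)$ lies in $\m^2$. Then each nonzero vector of $\mathcal L$ defines a quotient $\C[\epsilon]/\epsilon^2$ of $B(\D)$. By Lemma \ref{small}(2), if $\mathcal L$ contains a nonzero vector in the $j$th plane, then at most one other leg is long.

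If leg $j$ is short, then $\mathcal L$ does contain such a vector, since it lies in the hyperplane given by the linear part of $P^j$. In that case exactly one leg is long, $\mathcal L$ is a sum of lines, and we may take $V\in O_3$. Adding a general multiple of $t$ to the long leg turns $B(\D)$ into the Jacobi algebra of a reduced potential in $k$ variables. So $k\le2$ by Lemma \ref{onevertex}(1).

If all legs are long, then $k\le3$. Suppose that $k=3$. Then $\mathcal L$ meets no plane, so at least two of the terms $z_iz_j$ with $i\ne j$ occur in $V$. After rescaling and shearing, its quadratic part is $z_3(z_1+z_2)$ or $\frac12(z_1+z_2+z_3)^2$. A linear change in the third plane makes either of these a star, and Corollary \ref{stars}(1) applies.

\textbf{Step 2: type $A$.} Suppose that $k=1$, or that $k=2$ and $xy$ occurs in $V$. Then $z_1,t_1$ generate $F$. When $k=1$ they satisfy one relation of order one, which we regard as a second leg. When $k=2$ we write the second leg in terms of them. So $\D$ is equivalent to an exact star with $P^3=z$, and in general coordinates $p_1,p_2<\infty$.

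From now on $k=2$ and $V\in O_3$, so $p,q\ge2$. We shear away pure powers unless stated otherwise. If a leg is short, we write $\widetilde V$ for the potential obtained by shearing that leg to $t$ or $\tau$. Let $\alpha x^2y+\beta xy^2$ be the cubic part of $V$.

\textbf{Step 3: general cubic terms.} Suppose that one leg, say $P'$, is short, and that the quadratic form in $\partial_y\widetilde V$ is nondegenerate. After a general substitution $y\mapsto y+\lambda x$ and rescaling, the cubic part of $\widetilde V$ is $(x+y)^3+\gamma y^3$ modulo $x^3$, with $\gamma\ne0$. Lemma \ref{flatten}(1) gives a $4$-flat star with two short legs having $p_j=2$, and Lemma \ref{flatten}(2) applies. We exclude this case from now on.

Suppose that $\alpha\beta\ne0$. If $P'$ is short, the quadratic form is a square, and a substitution makes $\alpha=\beta=0$. The same holds if $P$ is short. If both legs are long, the cubic part rescales to $(x+y)^3$ modulo pure powers. Then Lemma \ref{flatten}(1) and Corollary \ref{stars}(2) apply.

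\textbf{Step 4: the cubic $xy^2$.} By Step 3, $P'$ is long. If $p=2$, then $P$ is also long by Step 3. Lemma \ref{moves}, with both weights slightly above $\frac13$, then adds $x^2y$ and returns us to Step 3. If $q=2$, the same lemma removes $xy^2$. So assume that $p,q\ge3$.

Setting $y=0$ gives a quotient $\C[x]/x^3$. By Lemma \ref{small}(2), $P'$ has two branches, and at least one has $r_i\ge2$. If $p=3$, the datum is of type I or II.

If $p\ge4$, then $x^3y$ occurs in $V$, since otherwise there is a quotient $\C[x]/x^4$. Lemma \ref{twolegs}(1) shows that one branch of $P'$ has $r_i=1$. Rescale and shear so that $V_0$ is as in type III. We still have $p\ge4$, and so $p=4$ by Lemma \ref{twolegs}(2). The datum is of type III.

\textbf{Step 5: no cubic terms.} If $p,q\ge3$, adding general multiples of $t$ and $\tau$ to the legs contradicts Lemma \ref{onevertex}(2). So assume that $p=2$. If $q=2$, Lemma \ref{flatten}(2) applies, so let $q\ge3$. Lemma \ref{moves}, with both weights slightly above $\frac14$, gives
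\[
V=a\,xyxy+b\,xy^3+O_5 .
\]
Modulo $x^2$, we have $(y+\lambda x)^4\equiv y^4+4\lambda xy^3+2\lambda^2xyxy$.

(a) \emph{$P'$ is short.} Then $P$ is long, so by Lemma \ref{small}(2) one of $xy^3$ and $y^4$ occurs in $\widetilde V$. The quartics $(y+\lambda x)^4$ trace out a smooth conic, minus the point $xyxy$. So the quartic part of $\widetilde V$ is a combination of one or two of them. If there are two, a substitution and Lemma \ref{flatten} give an exact star of type $(2,3,3)$. If there is one, we reach $q=3$ and $V\in O_5$, which is treated in Step 6.

(b) \emph{$P'$ is long and $q=3$.} Lemma \ref{moves} removes $xy^3$. If $a\ne0$, then \eqref{fourfive} and Lemma \ref{flatten} give an exact star of type $(2,3,3)$. If $a=0$, go to Step 6.

(c) \emph{$P'$ is long and $q\ge4$.} If $ab\ne0$, the quartic part rescales to $(x+y)^4$ modulo $x^2$ and $y^4$. Then Lemma \ref{flatten}(1) and Corollary \ref{stars}(3) apply.

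If $a=0$, then $o_3(P')\le3$ by Lemma \ref{twolegs}(1). So $r(P')=(r,1)$ up to order, with $r\ge3$. If also $b=0$, the third leg $P^3=t$ is deep, contrary to Lemma \ref{affine}(2). So the datum is of type IV.

If $a\ne0$ and $b=0$, then $P$ is short by Lemma \ref{small}(2). If $q\ge5$, adding a general multiple of $\tau$ to $P'$ contradicts Lemma \ref{onevertex}(2) with weights $2,1$. So $q=4$. Exchange the two legs, pass to $\widetilde V$, rescale, and substitute $y\mapsto y+x^2$. The datum is then of type V.

\textbf{Step 6: $(p,q)=(2,3)$ and $V\in O_5$.} Use Lemma \ref{moves} to remove the words of degrees five and six containing $x^2$ or $y^3$. If $xyxy^2$ occurs, then \eqref{fourfive} and Lemma \ref{flatten} give an exact star of type $(2,3,4)$. Otherwise
\[
V=\gamma(xy^2)^2+\delta(xy)^3+O_7.
\]
Adding general multiples of $t$ and $\tau$ to the legs, Lemma \ref{onevertex}(3) shows that $\gamma\delta\ne0$. Since $(x+y)^6\equiv3(xy^2)^2+2(xy)^3$, rescaling and Lemma \ref{flatten} give an exact star of type $(2,3,5)$.
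\end{proof}

\section{Geometric Application}

\subsection{Construction of the 3-folds}\label{construction}
Let $C=\mathbb P^1$, with coordinates $u$ and $w=u^{-1}$. To \emph{attach} $P$ at $u=0$ to a chart $\C[u][[z,t]]$ means to replace the chart by
\[
\C[u][[z,t,v]]/(uv-P(z,t)).
\]
This changes nothing away from $u=0$. We construct two kinds of formal 3-fold $\X$ along $C$.

For an exact star, glue $\C[u][[\zeta,t]]$ to $\C[w][[y,t]]$ by $y=w\zeta$. Attach $P^1(\zeta,t)$ at $u=0$, $P^2(y,t)$ at $w=0$, and $P^3(-\zeta,t)$ at $u=1$. The form $du\,d\zeta\,dt/u(u-1)$ trivialises the canonical sheaf.

For two legs, let $H$ lie in the ideal $\mathfrak h=(\zeta^3,\zeta^2\sigma,\sigma^2)$ of $\cO^\circ=\C[u^{\pm1}][[\zeta,\sigma]]$. Glue $\C[u][[\zeta,t]]$ to $\C[w][[y,\tau]]$ by
\begin{equation}\label{glue}
t=\sigma+\partial_\zeta H,\qquad uy=\zeta+\partial_\sigma H,\qquad\tau=-u\sigma .
\end{equation}
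Attach $P(\zeta,t)$ at $u=0$ and $P'(y,\tau)$ at $w=0$, and call the resulting charts $\cO_+$ and $\cO_-$. The form $du\,d\zeta\,dt/u$ trivialises the canonical sheaf.

To obtain a potential from $H$, lift it to a noncommutative series in $\zeta,\sigma$. Write $[\;]_0$, $[\;]_{<0}$ and $[\;]_{>0}$ for the parts with the indicated powers of $u$. The equations
\begin{equation}\label{modes}
\sigma=-[\partial_\zeta H]_{<0},\qquad\zeta=x+uy-[\partial_\sigma H]_{>0}
\end{equation}
have a unique solution in $\C[u^{\pm1}]\langle\!\langle x,y\rangle\!\rangle$, found by iteration. Define
\[
V_H=[\,\zeta\sigma+H-uy\sigma\,]_0 .
\]
The equations \eqref{modes} say that this expression is stationary in the coefficients of $\zeta-x$ and of $\sigma$. Hence
\[
\partial_xV_H=[\sigma+\partial_\zeta H]_0,\qquad\partial_yV_H=[-u\sigma]_0 .
\]
If $H=E(u,\zeta)$, then $V_H=[E(u,x+uy)]_0$. This special case recovers the necklace potentials of Ferrari \cite{Fe} and Brown--Wemyss \cite{BW3}.

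Let $\D$ be the exact star, or the datum with legs $P,P'$ and potential $V_H$. Both $\X$ and $B(\D)$ depend only on the product of the branches in each leg, and make sense for any nonzero series without constant term.

\begin{lemma}\label{null}
Iterated extensions of $\cO_C(-1)$ on $\X$ are equivalent to finite dimensional $B(\D)$-modules $M$. The fibre over the $j$th attaching point is $M$, viewed as a $\C[[z_j,t_j]]$-module.
\end{lemma}
\begin{proof}
Such a sheaf pushes forward to $M\otimes\cO(-1)$ on $\mathbb P^1$. It is given by strictly triangular commuting matrices for the fibre coordinates. These are polynomial in $u$ on one chart and in $w$ on the other, and satisfy the gluing equations. The coordinate $v$ acts exactly when the leg vanishes on the fibre at the attaching point.

For a star, $t$ is constant and $\zeta=x+uy$, and the claim follows.

For two legs, let $x,y$ be the values of the coordinates $\zeta,y$ at $u=0$ and $w=0$. The polynomiality conditions are exactly \eqref{modes}, so the matrices are determined by $x$ and $y$. The values of $t$ and $\tau$ at the attaching points are $\partial_xV_H$ and $\partial_yV_H$. So $M$ is a $B(\D)$-module.

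Conversely, we must check that $[\zeta,\sigma]=0$ on every $B(\D)$-module. The identity $[\zeta,\partial_\zeta H]+[\sigma,\partial_\sigma H]=0$ gives
\[
[\zeta,\sigma+\partial_\zeta H]=[\zeta+\partial_\sigma H,\sigma].
\]
The left side is polynomial in $u$ and the right side is polynomial in $w$. So both equal $[x,\partial_xV_H]=0$. Since $\partial_\zeta H$ has order at least two, Nakayama's lemma gives $[\zeta,\sigma]=0$.
\end{proof}

\subsection{Contracting the Curve}
Call a global function $f$ on $\X$ an \emph{elephant} if it vanishes on $C$, the surface $Y=\{f=0\}$ has at worst Du Val singularities, and the preimage of $C$ in the minimal resolution of $Y$ is an ADE configuration. The preimage always consists of $(-2)$-curves, so the last condition is equivalent to $H^1(\cO_Y)=0$.

\begin{prop}\label{contract}
Suppose that $\X$ has an elephant. Then $H^1(\cO_\X)=0$. If $\D$ is a finite datum, then $\Lambda(\D)$ is the contraction algebra of a crepant resolution of an isolated cDV singularity.
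\end{prop}
\begin{proof}
The surface $Y$ is the completion of a partial crepant resolution of a Du Val singularity \cite{Ar}. In particular $H^1(\cO_Y(n))=0$ for $n\ge0$, where $\cO(1)$ is pulled back from $\mathbb P^1$. By $f$-adic completeness, $H^1(\cO_\X(n))=0$, and the ring $S=\bigoplus_{n\ge0} H^0(\cO_\X(n))$ reduces modulo $f$ to the section ring of $Y$. So $R=S_0$ is a complete local cDV singularity, and $S$ is finitely generated over $R$.

The scheme $X=\operatorname{Proj}S$ has completion $\X$, as may be checked modulo $f$. The map $X\to\Spec R$ is birational and crepant. The only singularities of $X$ are the points $uv=P^j$. Blowing up the ideals $(u,P^j_1\cdots P^j_i)$ resolves them, and any ordering of the branches may be used. We obtain a crepant resolution $\widetilde X\to\Spec R$.

The modules over its contraction algebra $A_\con$ are the coherent sheaves on $\widetilde X$ with no cohomology, and the simples are the sheaves $\cO(-1)$ on the exceptional curves \cite{V1,DW1,W1}. Apply the equivalence of \cite{V1} to $\widetilde X\to X$. It identifies these sheaves with those modules, over a sheaf of algebras on $X$, whose $\cO_X$-component $\mathcal M$ has no cohomology. The finite length objects are those for which $\mathcal M$ is an iterated extension of $\cO_C(-1)$.

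Away from the singular points there is no further structure. At a point $uv=P$, the algebra is given by a doubled $m$-cycle over $\C[[z,t]]$ \cite[\S5]{IW}. For a suitable order of blowing up, a module is therefore a chain
\[
\mathcal M=\mathcal M_m\xrightarrow{b_m}\cdots\xrightarrow{b_2}\mathcal M_1\xrightarrow{b_1}\mathcal M_0=\mathcal M
\]
with composite $u$, together with maps $a_i$ in the other direction such that both composites of $a_i$ and $b_i$ are $P_i$.

Since $u$ is injective on $\mathcal M$, the quotients $N_i=\mathcal M_i/\mathcal M_m$ form an $L(P)$-module with $N_0=\mathcal M/u\mathcal M$. This construction is inverted by taking $\mathcal M_i=N_i\times_{N_0}\mathcal M$, with maps $(b_i,1)$ and $(a_i,P_i)$. Together with Lemma \ref{null}, this shows that $A_\con$ and $\Lambda(\D)$ have equivalent categories of finite length modules. Both are basic and complete, so they are isomorphic. As $A_\con$ is finite dimensional, $R$ is an isolated singularity \cite{DW2}.
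\end{proof}

For an exact star as in Theorem \ref{classification}, the function $t$ is an elephant. Indeed, $t=0$ has an $A_{p_j-1}$ singularity at each attaching point, and $C$ meets an end of each chain.

\subsection{The Exceptional Families}
In each row of Definition \ref{exceptional}, we have $V_0=V_E$ for the function $E(u,\zeta)$ given below. Let $\X_0$ be the 3-fold built from $E$, $\ini P$ and $\ini P'$. Write $v_0=\ini P/u$ and $v=\ini P'/w$.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c}
&\partial_\zeta E&f\text{ in }\cO_-&f\text{ in }\cO_+\\\hline
\mathrm I&w^2\zeta^2&y^2-w\tau+v&t+\zeta v_0-2u\zeta^2t+u^3t^2\\
\mathrm{II}&w^2\zeta^2&y^2-w\tau+v&(1-u\zeta)t+v_0\\
\mathrm{III}&w^2\zeta^2+w\zeta^3+\zeta^4&y^2-w\tau+v&(1-u\zeta)t+u\zeta^5\\
\mathrm{IV}&w^3\zeta^3&y^3-w\tau+v&(1-u\zeta)t+v_0^2\\
\mathrm V&w^3\zeta^2+w^2\zeta^3+\mu w\zeta^4&wy^2-w\tau+yv&(1-u\zeta)t+(1-\mu)v_0+\mu\zeta^5
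\end{array}
\]

\begin{lemma}\label{model}
In each row, $f$ is an elephant on $\X_0$.
\end{lemma}
\begin{proof}
The two expressions agree, since $y=w\zeta$ and $\tau=u(\partial_\zeta E-t)$. On $\cO_+$ we can solve $f=0$ for $t$, leaving $uv_0=\text{unit}\cdot\zeta^p$ with $p=3,3,4,2,4$ respectively. Here $C$ meets an end of the $A_{p-1}$ chain. At $w=0$, the surface is as follows.
\begin{itemize}
\item In type I it is $\tau^2-w^2\tau+wy^2=0$, of type $D_5$. As $C$ is smooth, it meets an end node, so the configuration is $D_8$ or $E_8$.
\item In types II and III it is $\tau(y-w^2)+wy^2=0$, and in type V it is the same with $v$ in place of $\tau$. This has type $A_4$.
\item In type IV it is $\tau(y-w^2)+wy^3=0$, of type $A_6$.
\end{itemize}
In types II--V, the function $y-w^2$ has order two on $C$, so $C$ meets the second node of the chain. The configurations are $E_7$, $E_8$, $E_8$ and $E_8$.
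\end{proof}

Give $\zeta$, $\sigma$ and $u$ weights $\omega_x$, $1-\omega_x$ and $\omega_x-\omega_y$, so that $E$ has weight one. The next lemma shows that every higher term of the potential comes from a change of gluing. Its proof uses Tate's description of residues as traces \cite{Ta}.

\begin{lemma}\label{toeplitz}
In each weight $d>1$, the space $B_0/[B_0,B_0]$ is spanned by the elements $[G]_0$, where $G\in\mathfrak h$ is a monomial of weight $d$, evaluated on the solution of \eqref{modes} for $H=E$.
\end{lemma}
\begin{proof}
Let $A=B_0/\m^N$ with $N\gg0$. Lemma \ref{null} gives a homomorphism $\cO^\circ\to A[u^{\pm1}]$, which sends $\cO_+$ into $A[u]$ and $\cO_-$ into $A[w]$. For $g\in\cO^\circ$, let $T_g$ be the operator on $A[u]$ that multiplies by $g$ on the left and discards the negative powers of $u$. Then $T_hT_g=T_{hg}$ whenever $g\in\cO_+$ or $h\in\cO_-$.

By Lemma \ref{model} and Proposition \ref{contract}, we have $\cO^\circ=\cO_++\cO_-$. So the products $T_gT_h$, with $g\in\cO_+$ and $h\in\cO_-$, span an algebra. This contains the projection $\pi=1-T_uT_w$ onto the constant term, and hence $\pi T_\zeta\pi=x\pi$ and $\pi T_{w\zeta}\pi=y\pi$. Thus, for any $a\in A$, we can write $a\pi=\sum T_{g_i}T_{h_i}$.

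Evaluating on high powers of $u$ shows that $\sum g_ih_i$ maps to zero. Summing the diagonal entries of $a\pi=\sum(T_{g_i}T_{h_i}-T_{g_ih_i})$ now gives
\[
a=-\sum_i\operatorname{Res}\,(dg_i)\,h_i .
\]
On the overlap, $(u,\zeta,f)$ are coordinates. The image of $f$ lies in $A[u]\cap A[w]$, so it is constant. Modulo commutators the chain rule holds, and so $a$ is the residue of a form $G_1\,du+G_2\,d\zeta$ with $G_1,G_2\in\cO^\circ$. Subtracting an exact form removes $G_2$. Hence $a\equiv[G]_0$ for some $G\in\cO^\circ$.

It remains to discard the monomials of weight $d>1$ outside $\mathfrak h$. Those of the form $u^k\zeta^i$ with $i\le2$ contribute zero, since $\omega_x,\omega_y<\frac12$. The monomials $u^k\sigma$ and $u^k\zeta\sigma$ contribute zero if $k\le0$; here $\zeta\sigma$ itself has weight one, so does not occur. If $k>0$, we may replace $\sigma$ by $-\partial_\zeta E$, because $t$ is polynomial in $u$.
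\end{proof}

\begin{prop}\label{excgeo}
Every exceptional datum is equivalent to one with potential $V_H$, whose 3-fold $\X$ has an elephant.
\end{prop}
\begin{proof}
Start with $H=E$, and suppose that $V$ and $V_H$ agree below weight $d$. By Lemma \ref{toeplitz}, their difference in weight $d$ has class $[G]_0$ for some $G\in\mathfrak h$. By stationarity,
\[
V_{H+G}=V_H+[G]_0+(\text{weight}>d).
\]
Replace $H$ by $H+G$, and use Lemma \ref{moves} to remove the remaining difference in weight $d$. We only use monomials with $[G]_0\ne0$, so each $\zeta^i\sigma^j$ occurs with finitely many powers of $u$. The process therefore converges, giving $V=V_H$ with $H=E+(\text{weight}>1)$ and with the initial forms of the legs unchanged.

Rescaling the coordinates by powers of $\hbar$ according to their weights gives a flat family over $\C[[\hbar]]$, with special fibre $\X_0$ and geometric generic fibre $\X_K$. Since $H^1(\cO_{\X_0})=0$, the function $f$ lifts to the family, and we may take the lift to vanish on $C$. On the generic fibre its zero locus has at worst Du Val singularities, as these deform only to Du Val singularities. Moreover, $H^1(\cO)$ vanishes on every infinitesimal neighbourhood of $C$, by semicontinuity. So $\X_K$ has an elephant.

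Finally, there is a field isomorphism $K\cong\C$ fixing the countably many coefficients of $H$, $P$ and $P'$. It carries $\X_K$ to $\X$.
\end{proof}

\subsection{Main Results}

\begin{thm}\label{main}
An algebra is balanced if and only if it is the contraction algebra of a crepant resolution of a complete local isolated cDV singularity.
\end{thm}
\begin{proof}
These contraction algebras are balanced by \cite{V2,W1,DW2}. Conversely, let $\Lambda$ be balanced. If it has one vertex, the result is \cite[Theorem 1.3]{Bi}.

Otherwise, Propositions \ref{roots}(3), \ref{centred} and \ref{legs} show that $\Lambda$ is derived equivalent to $\Lambda(\D)$, for a finite datum $\D$ with a long leg. By Theorem \ref{classification} and Proposition \ref{excgeo}, we may assume that $\D$ comes from a 3-fold of \S\ref{construction} with an elephant. By Proposition \ref{contract}, $\Lambda(\D)$ is the contraction algebra of a crepant resolution of an isolated cDV singularity $R$.

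By \cite[Corollary 1.5]{Au}, every basic algebra derived equivalent to $\Lambda(\D)$ is the contraction algebra of a minimal model of $R$. All these minimal models are smooth, since they are related by flops.
\end{proof}

\begin{cor}\label{bijection}
Taking contraction algebras gives a bijection between isomorphism classes of complete local isolated cDV singularities admitting a crepant resolution, and derived equivalence classes of balanced algebras.
\end{cor}
\begin{proof}
The map is well defined and injective by \cite{Au,JKM}. It is surjective by Theorem \ref{main}.
\end{proof}

\begin{cor}\label{categories}
Let $W$ be a reduced potential on a connected quiver $Q$, with $\Lambda=\Jac(Q,W)$ finite dimensional and cluster category $\cC$. The following are equivalent.
\begin{enumerate}
\item $Q$ is symmetric.
\item $\cC$ satisfies $\Sigma^2\cong\mathrm{id}$ and has finitely many basic maximal rigid objects.
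\item $\cC\simeq\underline{\mathrm{CM}}\,R$ for a complete local isolated cDV singularity $R$.
\end{enumerate}
\end{cor}
\begin{proof}
Assume (1), and let $R$ be given by Theorem \ref{main}. By the proof of Lemma \ref{mutation}, both $\cC$ and $\underline{\mathrm{CM}}\,R$ have a cluster-tilting object which is fixed by $\Sigma^2$ and has endomorphism algebra $\Lambda$. An algebraic, Hom-finite, Krull--Schmidt triangulated category with such an object is determined by the connected algebra $\Lambda$ \cite{JM,JKM}. This gives (3). That (3) implies (2) is explained in \cite[\S4]{Au}.

Assume (2). Then $\Lambda$ is a symmetric algebra. By (S2) and (S3), every nonzero class in $K_0(\operatorname{proj}\Lambda)$ is represented by a two-term presilting complex $P$. This has no negative self-extensions, so its Euler pairing with itself is $\dim\End(P)>0$. Hence the Cartan matrix is nonsingular, and the projectives span $K_0(\operatorname{mod}\Lambda)\otimes\mathbb Q$. Each $e_i\Lambda$ is also the injective hull of $S_i$, so it lies in the radical of the Euler form of $\mathrm D_{\rm fd}(\Gamma)$. That form therefore vanishes, which is (1).
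\end{proof}

\end{document}
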